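# Kostka–Foulkes positivity for Demazure atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The partition functions of the colored five-vertex model are Demazure atoms multiplied by $\mathbf z^\rho$. We prove, in every finite Cartan type, that these polynomials expand in nonsymmetric Hall–Littlewood polynomials with coefficients in $\mathbb N[t]$. Without the factor $\mathbf z^\rho$ this is known to be false. Dually, every value of a standard Iwahori Whittaker function is a positive sum of Demazure characters once a Casselman–Shalika factor is removed. As a byproduct, every simple module in an integral block of category $\mathcal O$ has a Demazure flag.

## 1. Introduction

An irreducible character expands in Hall–Littlewood polynomials with coefficients in $\mathbb N[t]$. These coefficients are the Kostka–Foulkes polynomials, which are $t$-analogues of weight multiplicities. Their positivity is due to Lascoux and Schützenberger [LS1] in type A, and to Lusztig [Lu] and Kato [Ka] in general.

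Both sides of this expansion have nonsymmetric refinements. A character is a sum of *Demazure atoms* [LS2], and a Hall–Littlewood polynomial is a sum of nonsymmetric Hall–Littlewood polynomials, or *$t$-atoms*. Brubaker, Buciumas, Bump and Gustafsson [BBBG1, Theorem 4.4] showed that the atoms for $\mathrm{GL}(r)$, multiplied by $\mathbf z^\rho$, are partition functions of a colored five-vertex model. In [BBBG2] they did the same for Iwahori Whittaker functions, which are closely related to $t$-atoms.

It is natural to ask whether Kostka–Foulkes positivity survives this refinement. The direct guess is that Demazure characters expand positively in $t$-atoms. This would follow from the atom positivity conjecture of Blasiak, Haiman, Morse, Pun and Seelinger [BHMPS]. Alexandersson [Al] recently disproved both, with a Demazure character of degree fourteen. Hodges [Ho] had already shown that products of Demazure characters need not be atom positive.

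We will show that positivity holds in the normalization supplied by the lattice model. It holds for each atom separately, and in all Cartan types.

### 1.1. The results

Fix a root system of finite type with weight lattice $\Lambda$. The Demazure operators and their $t$-deformations are

$$
\partial_i=\frac{1-\mathbf z^{-\alpha_i}s_i}{1-\mathbf z^{-\alpha_i}},\qquad
\partial_i^\circ=\partial_i-1,\qquad
T_i=(1-t)\partial_i^\circ+ts_i,\qquad
T_i^*=(1-t)\partial_i+ts_i .
$$

Each family satisfies the braid relations, so it may be indexed by the Weyl group $W$. Write a weight as $\mu=w\lambda$, with $\lambda$ dominant and $w$ as short as possible. The *$t$-atom* and the *$t$-key* of index $\mu$ are

$$
A_\mu(t)=T_w\mathbf z^\lambda,\qquad \kappa_\mu(t)=T_w^*\mathbf z^\lambda .
$$

At $t=0$ they are the Demazure atom $A_\mu=\partial_w^\circ\mathbf z^\lambda$ and the Demazure character $\kappa_\mu=\partial_w\mathbf z^\lambda$. At $t=1$ both equal $\mathbf z^\mu$.

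**Theorem 1.1.** *For every weight $\nu$,*

$$
\mathbf z^\rho A_\nu=\sum_\mu K_{\nu\mu}(t)\,A_\mu(t)\qquad\text{with}\qquad K_{\nu\mu}(t)\in\mathbb N[t].
$$

*More generally, every product of polynomials $\mathbf z^\rho A_\nu$ has coefficients in $\mathbb N[t]$ in both the $t$-atom basis and the $t$-key basis.*

The statement passes to $\mathrm{GL}(r)$ by homogeneity. There $K_{\nu\mu}(1)$ counts the states of the colored five-vertex model for $\nu$ with Boltzmann weight $\mathbf z^\mu$. For example, take $\rho=(2,1,0)$ and $\nu=(0,0,3)$. The system has six states, and

$$
\mathbf z^\rho A_{003}=\mathbf z^{411}+\mathbf z^{321}+\mathbf z^{312}+\mathbf z^{231}+\mathbf z^{213}+\mathbf z^{222}.
$$

We have $A_{213}(t)=\mathbf z^{213}+(1-t)\mathbf z^{222}$, and the other five $t$-atoms with these indices are monomials. Hence

$$
\mathbf z^\rho A_{003}=A_{411}(t)+A_{321}(t)+A_{312}(t)+A_{231}(t)+A_{213}(t)+t\,A_{222}(t).
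$$

The second result concerns a split reductive $p$-adic group whose dual group has the given root system. Let $v^{-1}$ be the cardinality of the residue field. The Casselman–Shalika formula [CS] says that the spherical Whittaker function is an irreducible character times $\prod_{\alpha>0}(1-v\mathbf z^{-\alpha})$. Let $\phi_w$ ($w\in W$) be the standard basis of Iwahori Whittaker functions, normalized as in [BBBG2]. These functions are determined by their values at the elements $\varpi^{-\lambda}y$ with $y\in W$.

**Theorem 1.2.** *For all $w,y\in W$ and all $\lambda$, the expansion in powers of $v^{-1}$ of*

$$
\frac{(-1)^{\ell(w)+\ell(y)}\,\phi_w(\varpi^{-\lambda}y)}{\prod_{\alpha>0}(v\mathbf z^{-\alpha}-1)}
$$

*is a sum of Demazure characters with coefficients in $\mathbb N[v,v^{-1}]$.*

The sum is infinite, but only finitely many terms involve a given power of $v$. The underlying statement is about modules for a Borel subgroup $B$.

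**Theorem 1.3.** *Let $L$ be a simple module with integral weights in the category $\mathcal O$ attached to $B$. Then $L$ has an exhaustive increasing filtration by $B$-submodules whose successive quotients are dual Demazure modules.*

The closest earlier results are the following.

- Brubaker, Bump and Licata [BBL] expressed Iwahori Whittaker functions through Demazure–Lusztig operators. Lee, Lenart and Liu [LLL] studied their expansions in Demazure characters, with coefficients depending on $\mathbf z$.
- For $\mathrm{GL}(r)$, Blasiak, Morse and Pun [BMP] proved that tame nonsymmetric Catalan functions are positive sums of Demazure characters.
- Du, Jin and Lin [DJL] studied positivity for the product of a symmetric Hall–Littlewood polynomial and a $t$-atom.

### 1.2. Outline of the proofs

In Section 2 we recall that $t$-atoms and $t$-keys are dual bases. This makes $K_{\nu\mu}(t)$ a constant term, and hence an Euler characteristic for $B$-cohomology.

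In Section 3 we realize the ingredients of this constant term by mixed Hodge modules on the flag variety $X$. A $t$-key comes from the whole Hodge filtration of one module. The polynomial $\mathbf z^\rho A_\nu$ comes from the lowest step of the Hodge filtration of another, and the factor $\mathbf z^\rho$ arises from the canonical sheaf of a Schubert variety.

The main step is in Section 4. We join several Hodge modules along a common flag to obtain one Hodge module on $X^{k+1}$. Its associated graded sheaf is a direct sum, with one summand for each choice of Hodge degrees. The vanishing theorem of Davis and Vilonen [DV] therefore applies to each summand separately. In particular we may keep a single step of one filtration and all the steps of another. The three theorems are deduced in Sections 5 and 6.

The use of products of flag varieties to construct filtrations of $B$-modules goes back to Polo, Mathieu and van der Kallen; see [vdK]. Davis and Vilonen applied their theorem to the diagonal of $X\times X$ to recover a version of Broer's vanishing theorem, and our construction extends that one.

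## 2. Demazure operators

Let $N$ be the number of positive roots, and put

$$
D=\prod_{\alpha>0}(1-t\mathbf z^\alpha).
$$

We always expand $D^{-1}$ in powers of $t$. Directly from the definitions,

$$
T_i=t+\frac{1-t\mathbf z^{\alpha_i}}{1-\mathbf z^{\alpha_i}}\,(s_i-1),\qquad
T_i^*=T_i+1-t=tT_i^{-1}. \tag{2.1}
$$

The $T_i$ generate an action of the Hecke algebra $\mathcal H$, with $(T_i-t)(T_i+1)=0$. We use the Kazhdan–Lusztig basis [KL1] in the normalization

$$
C_w=\sum_{u\leqslant w}(-t)^{\ell(w)-\ell(u)}P_{u,w}(t^{-1})\,T_u .
$$

For dominant $\lambda$, let $R_\lambda$ be the $\mathbb Z[t]$-span of the monomials $\mathbf z^\mu$ whose dominant conjugate is $\leqslant\lambda$ in the dominance order. Define $R_{<\lambda}$ similarly. Both are stable under $\mathcal H$. For $\mu\in W\lambda$, let $\ell(\mu)$ be the length of the shortest $w$ with $\mu=w\lambda$.

Modulo $R_{<\lambda}$, the polynomial $T_i\mathbf z^\mu$ is a combination of $\mathbf z^\mu$ and $\mathbf z^{s_i\mu}$. It equals $\mathbf z^{s_i\mu}$ when $\langle\mu,\alpha_i^\vee\rangle>0$. By induction on $\ell(\mu)$, each of $A_\mu(t)$ and $\kappa_\mu(t)$ has the form

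$$
\mathbf z^\mu+\sum_{\nu\in W\lambda,\ \ell(\nu)<\ell(\mu)}c_\nu(t)\,\mathbf z^\nu \pmod{R_{<\lambda}}. \tag{2.2}
$$

So both families are $\mathbb Z[t]$-bases of $\mathbb Z[t][\Lambda]$.

Let $\operatorname{CT}$ denote the coefficient of $\mathbf z^0$, and define

$$
\langle f,g\rangle_t=\operatorname{CT}\Bigl(fg\,D^{-1}\prod_{\alpha>0}(1-\mathbf z^\alpha)\Bigr).
$$

The next proposition is a form of the known orthogonality of nonsymmetric Macdonald polynomials at $q=0$. We include a proof to fix the conventions.

**Proposition 2.1.** *We have $\langle A_\mu(t),\kappa_\nu(t)\rangle_t=\delta_{\mu,-\nu}$.*

*Proof.* By (2.1),

$$
\langle T_if,g\rangle_t=t\langle f,g\rangle_t+
\operatorname{CT}\Bigl((s_if-f)\,g\prod_{\alpha>0,\ \alpha\ne\alpha_i}\frac{1-\mathbf z^\alpha}{1-t\mathbf z^\alpha}\Bigr).
$$

The product is invariant under $s_i$, so $T_i$ is self-adjoint.

Let $\lambda,\lambda'$ be dominant and let $g\in R_{\lambda'}$. If $\langle\mathbf z^\lambda,g\rangle_t\neq0$, then $g$ contains a monomial $\mathbf z^{-\lambda-\gamma}$ with $\gamma$ a sum of positive roots. This forces $\lambda+\gamma\leqslant-w_0\lambda'$. By self-adjointness we may also exchange $\lambda$ and $\lambda'$. Hence $\mathcal H\mathbf z^\lambda$ and $\mathcal H\mathbf z^{\lambda'}$ are orthogonal unless $\lambda=-w_0\lambda'$.

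In that case only $\gamma=0$ contributes. Thus for $\nu\in W\lambda'$ the pairing $\langle\mathbf z^\lambda,\kappa_\nu(t)\rangle_t$ is the coefficient of $\mathbf z^{-\lambda}$ in $\kappa_\nu(t)$. By (2.2) this is $\delta_{\lambda,-\nu}$. This proves the proposition for dominant $\mu$.

Now suppose that it holds for $\mu$ and that $\langle\mu,\alpha_i^\vee\rangle>0$. Then $A_{s_i\mu}(t)=T_iA_\mu(t)$, while

$$
T_i\kappa_\nu(t)=
\begin{cases}
\kappa_{s_i\nu}(t)-(1-t)\kappa_\nu(t)&\text{if }\langle\nu,\alpha_i^\vee\rangle>0,\\
t\,\kappa_{s_i\nu}(t)&\text{if }\langle\nu,\alpha_i^\vee\rangle\leqslant0.
\end{cases}
$$

Since $\langle-\mu,\alpha_i^\vee\rangle<0$, the coefficient of $\kappa_{-\mu}(t)$ on the right is $\delta_{s_i\mu,-\nu}$. Self-adjointness gives the proposition for $s_i\mu$. ∎

For $h\in\mathcal H$ and dominant $\lambda$, we write

$$
F(h,\lambda)=\mathbf z^\rho D^{-1}\,h\,\mathbf z^\lambda .
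$$

## 3. Hodge modules on the flag variety

Let $G$ be the simply connected complex group with our root system. Let $B$ be the Borel subgroup whose roots are the *negative* roots, and let $X=G/B$. A $B$-module $E$ gives a vector bundle $\mathcal L(E)=G\times^BE$. We write $\mathcal L_\mu=\mathcal L(\mathbb C_\mu)$, and extend $\mathbf z^\mu\mapsto\mathcal L_\mu$ linearly to a map $f\mapsto\mathcal L_f$ into equivariant K-theory.

With these conventions $\mathcal L_\rho$ is ample and $\omega_X=\mathcal L_{-2\rho}$. The tangent bundle $\Theta_X$ has class $\sum_{\alpha>0}\mathcal L_\alpha$. Let $X_w^\circ=BwB/B$, with closure $X_w$ and boundary $\partial X_w$.

For finite-dimensional $E$ we have $H^i(B,E)=H^i(X,\mathcal L(E))^G$. The Weyl character formula then gives

$$
\sum_i(-1)^i\dim H^i(B,E)=\operatorname{CT}\Bigl(\operatorname{ch}E\prod_{\alpha>0}(1-\mathbf z^\alpha)\Bigr). \tag{3.1}
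$$

We use Saito's mixed Hodge modules [Sa1, Sa2], viewed as filtered left $\mathcal D$-modules. The constant Hodge module on a smooth variety has $F_{-1}=0$ and $F_0=\mathcal O$. We write $\operatorname{gr}_pM=F_pM/F_{p-1}M$, a coherent sheaf.

The constant Hodge module on $X_w^\circ$ has a $!$-extension $\Delta_w$, a $*$-extension $\nabla_w$, and an intermediate extension $\mathrm{IC}_w$. We call these the *Schubert Hodge modules*. They are $B$-equivariant, together with their filtrations. We need the following standard facts.

**(a) Exactness and products** [Sa1, Sa2]. The functors $\operatorname{gr}_p$ are exact, and $\operatorname{gr}_p(M(-1))=\operatorname{gr}_{p+1}M$. An external product of mixed Hodge modules is a mixed Hodge module with the tensor product filtration.

**(b) Direct images** ([Sa1, §2.3], [Sa2, §3.11]). Let $\operatorname{Sp}(M)=\operatorname{gr}M\otimes\bigwedge^\bullet\Theta_X$ be the Koszul complex of $\operatorname{gr}M$, graded with $\Theta_X$ in degree one. Let $\pi:Z\to X_w$ be a Bott–Samelson resolution with normal crossing boundary $\partial Z$. Put $\epsilon=0$ if $M=\Delta_w$ and $\epsilon=1$ if $M=\nabla_w$. Then the part of $\operatorname{Sp}(M)$ of degree $N-\ell(w)+k$ is naturally isomorphic to

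$$
\omega_X^{-1}\otimes R\pi_*\Bigl(\omega_Z(\epsilon\,\partial Z)\otimes{\textstyle\bigwedge^k}\Theta_Z(-\log\partial Z)\Bigr)[k]. \tag{3.2}
$$

**(c) Composition factors** ([KL2], [Ta]). The composition factors of $\Delta_w$ are Tate twists of the modules $\mathrm{IC}_u$. In the Grothendieck group,

$$
[\mathrm{IC}_w]=\sum_{u\leqslant w}(-1)^{\ell(w)-\ell(u)}P_{u,w}(\mathbb L)\,[\Delta_u],
$$

where $\mathbb L$ is the Tate twist $(-1)$. Since $B$ is connected, the maps in a composition series are equivariant.

The deep input is the following theorem.

**Theorem 3.1** (Davis–Vilonen [DV, Theorem 1.3]). *Let $M$ be any mixed Hodge module on the flag variety of a connected complex reductive group. Let $\lambda$ be a dominant weight, possibly singular. Then $H^i(F_pM\otimes\mathcal L_{\lambda-\rho})=0$ for all $p$ and all $i>0$.*

By the long exact sequence, the same vanishing holds for $\operatorname{gr}_pM$. For a Schubert Hodge module $M$ and dominant $\lambda$, define the finite-dimensional $B$-module

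$$
\Gamma_p(M,\lambda)=H^0(X,\operatorname{gr}_pM\otimes\mathcal L_{\lambda-\rho}).
$$

The next formula is a version of the description of Hodge-theoretic classes by Hecke operators in [Ta], [AMSS] and [MS].

**Proposition 3.2.** *Let $(M,h)$ be one of $(\Delta_w,T_w)$, $(\nabla_w,T_w^*)$ or $(\mathrm{IC}_w,C_w)$. Then*

$$
\sum_pt^p\operatorname{ch}\Gamma_p(M,\lambda)=t^{N-\ell(w)}F(h,\lambda).
$$

*Proof.* By Theorem 3.1 we may compute Euler characteristics. The third case follows from the first by (a) and (c), since $\mathbb L$ acts as $t^{-1}$.

For the first two cases, write $\Lambda_{-t}\mathcal V=\sum_k(-t)^k\bigwedge^k\mathcal V$ and define

$$
\Psi_Z(f)=\chi\bigl(Z,\ \omega_Z(\epsilon\,\partial Z)\otimes\Lambda_{-t}\Theta_Z(-\log\partial Z)\otimes\pi^*\mathcal L_f\bigr).
$$

The graded class of $\operatorname{Sp}(M)$ is $\mathcal L_D\cdot\sum_pt^p[\operatorname{gr}_pM]$. Multiply it by the class corresponding to $\mathbf z^{\lambda-\rho}D^{-1}$ and use (3.2). This gives

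$$
\sum_pt^p\operatorname{ch}\Gamma_p(M,\lambda)=t^{N-\ell(w)}\,\Psi_Z(\mathbf z^{\lambda+\rho}D^{-1}). \tag{3.3}
$$

Let $s_i$ be the last letter of the reduced word defining $Z$, and put $\alpha=\alpha_i$. Then $Z$ is a $\mathbb P^1$-bundle over the Bott–Samelson variety $Z'$ of the shorter word. Its boundary consists of a section $\sigma$ and the preimage of $\partial Z'$. The relative tangent bundle is $\pi^*\mathcal L_\alpha$, and the relative logarithmic tangent bundle is $\pi^*\mathcal L_\alpha(-\sigma)$. So the class defining $\Psi_Z$ is the pullback of the corresponding class on $Z'$, multiplied by

$$
\pi^*\mathcal L_{-\alpha}-t\,\mathcal O(-\sigma)\quad(\epsilon=0),\qquad\quad
\pi^*\mathcal L_{-\alpha}(\sigma)-t\,\mathcal O\quad(\epsilon=1).
$$

Pushing forward to $Z'$ applies $\partial_i$ to $f$. Restricting to $\sigma$ leaves $f$ unchanged, and the normal bundle of $\sigma$ is the pullback of $\mathcal L_\alpha$. Therefore $\Psi_Z(f)=\Psi_{Z'}\bigl((U_i+\epsilon(1-t))f\bigr)$, where

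$$
U_i=\partial_i\,\mathbf z^{-\alpha}-t\,\partial_i^\circ
=\frac{1-t}{\mathbf z^\alpha-1}+\frac{t-\mathbf z^\alpha}{\mathbf z^\alpha-1}\,s_i .
$$

For the empty word, $\Psi_Z$ is the identity.

The operator $s_i$ multiplies $\mathbf z^\rho D^{-1}$ by $\mathbf z^{-\alpha}(1-t\mathbf z^\alpha)/(1-t\mathbf z^{-\alpha})$. Comparing with (2.1), we find

$$
U_i\circ\mathbf z^\rho D^{-1}=\mathbf z^\rho D^{-1}\circ T_i .
$$

Substituting in (3.3) proves the proposition. ∎

Taking the lowest power of $t$, we obtain for $\nu=w\lambda$, with $w$ shortest,

$$
\operatorname{ch}\Gamma_{N-\ell(w)}(\Delta_w,\lambda)=\mathbf z^\rho A_\nu. \tag{3.4}
$$

For $\mathrm{GL}(r)$, the lowest Hodge piece thus has the five-vertex partition function as its character.

## 4. A vanishing theorem

**Theorem 4.1.** *Let $M_1,\dots,M_k$ be Schubert Hodge modules, let $\lambda_0,\dots,\lambda_k$ be dominant weights, and let $p_1,\dots,p_k$ be integers. Put*

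$$
E=\mathbb C_{\lambda_0-\rho}\otimes\Gamma_{p_1}(M_1,\lambda_1)\otimes\cdots\otimes\Gamma_{p_k}(M_k,\lambda_k).
$$

*Then $H^i(X,\mathcal L(E))=0$ for $i>0$. In particular $H^i(B,E)=0$ for $i>0$.*

*Proof.* Identify $G\times^BX$ with $X\times X$ by $(g,x)\mapsto(gB,gx)$. If $M_j$ is an extension from $X_w^\circ$, let $\widetilde M_j$ be the extension of the same kind from the $G$-orbit $G\times^BX_w^\circ$.

Cover the first factor $X$ by open sets $U$ over which $G\to X$ has a section. Such a section identifies the orbit over $U$ with $U\times X_w^\circ$. It therefore identifies $\widetilde M_j$ with $\mathcal O_U\boxtimes M_j$, and

$$
F_p\widetilde M_j=G\times^BF_pM_j .
$$

Consider the embedding

$$
\iota:X^{k+1}\to(X\times X)^k,\qquad (x_0,\dots,x_k)\mapsto\bigl((x_0,x_1),\dots,(x_0,x_k)\bigr).
$$

In the derived category of mixed Hodge modules, set

$$
\mathcal M=\iota^*\bigl(\widetilde M_1\boxtimes\cdots\boxtimes\widetilde M_k\bigr)[-(k-1)N].
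$$

Over $U$, the map $\iota$ is the product of the diagonal $U\to U^k$ and the identity of $X^k$. The external product is constant in the $U^k$ direction. Hence over $U$ we have

$$
\mathcal M=\mathcal O_U\boxtimes M_1\boxtimes\cdots\boxtimes M_k .
$$

Thus $\mathcal M$ is a single mixed Hodge module, and its filtration is the pullback of the tensor product filtration. Under the identification $X^{k+1}=G\times^BX^k$ this gives

$$
\operatorname{gr}_p\mathcal M=\bigoplus_{a_1+\cdots+a_k=p}G\times^B\bigl(\operatorname{gr}_{a_1}M_1\boxtimes\cdots\boxtimes\operatorname{gr}_{a_k}M_k\bigr). \tag{4.1}
$$

Now $X^{k+1}$ is the flag variety of $G^{k+1}$, and $(\lambda_0,\dots,\lambda_k)$ is dominant for this group. By Theorem 3.1, the sheaf

$$
\operatorname{gr}_p\mathcal M\otimes\bigl(\mathcal L_{\lambda_0-\rho}\boxtimes\cdots\boxtimes\mathcal L_{\lambda_k-\rho}\bigr)
$$

has no higher cohomology. Take $p=p_1+\cdots+p_k$, and let $\mathcal G$ be its direct summand indexed by $(p_1,\dots,p_k)$ in (4.1). Then $\mathcal G$ has no higher cohomology either.

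Finally, push $\mathcal G$ forward along the projection to $x_0$. By Theorem 3.1 for each $M_j$ and the Künneth formula, the higher direct images vanish and the direct image is $\mathcal L(E)$. The Leray spectral sequence completes the proof. ∎

## 5. Proof of Theorem 1.1

Call a $B$-module *admissible* if it is a tensor product of finitely many modules $\Gamma_p(M,\lambda)$ and a character $\mathbb C_{\lambda_0}$ with $\lambda_0$ dominant. We will prove a more general statement than Theorem 1.1.

**Theorem 5.1.** *Let $E$ be admissible, let $\lambda$ be dominant, and let $(M,h)$ be as in Proposition 3.2. Then*

$$
t^{N-\ell(w)}\langle\operatorname{ch}E,\ h\mathbf z^\lambda\rangle_t
=\sum_pt^p\dim H^0\bigl(B,\ E\otimes\Gamma_p(M,\lambda)\otimes\mathbb C_{-\rho}\bigr). \tag{5.1}
$$

*Consequently $\operatorname{ch}E$ has coefficients in $\mathbb N[t]$ in both the $t$-atom basis and the $t$-key basis.*

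*Proof.* Multiply the formula of Proposition 3.2 by $\mathbf z^{-\rho}\operatorname{ch}E\prod_{\alpha>0}(1-\mathbf z^\alpha)$ and take the constant term. By (3.1), this gives (5.1) with an Euler characteristic in place of $\dim H^0$. The higher cohomology vanishes by Theorem 4.1, so (5.1) holds.

By Proposition 2.1, the coefficient of $A_\mu(t)$ in $\operatorname{ch}E$ is $\langle\operatorname{ch}E,\kappa_{-\mu}(t)\rangle_t$. It lies in $\mathbb Z[t]$ by (2.2). Its coefficients are nonnegative by (5.1) with $M=\nabla_w$, where $-\mu=w\lambda$ and $w$ is shortest. Taking $M=\Delta_w$ instead gives the coefficient of $\kappa_\mu(t)$. ∎

*Proof of Theorem 1.1.* By (3.4), every product of polynomials $\mathbf z^\rho A_\nu$ is the character of an admissible module. Apply Theorem 5.1. ∎

Let $\chi_\lambda$ be the irreducible character of highest weight $\lambda$. Lusztig's $t$-analogue of weight multiplicity $m_\lambda^\gamma(t)$ is the coefficient of $\chi_\lambda$ in $\partial_{w_0}(\mathbf z^\gamma D^{-1})$. Equivalently,

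$$
m_\lambda^\gamma(t)=\langle\chi_{-w_0\lambda},\mathbf z^\gamma\rangle_t. \tag{5.2}
$$

Since $\mathrm{IC}_{w_0}=\mathcal O_X$, every irreducible $G$-module is admissible. So Theorem 5.1 contains the classical positivity of $m_\lambda^\gamma(t)$ for all dominant $\gamma$. It also refines that positivity along Demazure atoms.

**Corollary 5.2.**

1. *The number $K_{\nu\mu}(1)$ is the coefficient of $\mathbf z^{\mu-\rho}$ in $A_\nu$. In particular $K_{\nu\mu}(t)\ne0$ if and only if that monomial occurs in $A_\nu$.*
2. *If $\lambda$ is dominant and $\gamma$ is dominant and regular, then*

$$
m_\lambda^\gamma(t)=\sum_{\nu\in W(-\lambda)}K_{\nu,\,\rho-\gamma}(t).
$$

*Proof.* Part 1 follows from $A_\mu(1)=\mathbf z^\mu$ and positivity.

For part 2, the weight $\gamma-\rho$ is dominant, so $\kappa_{\gamma-\rho}(t)=\mathbf z^{\gamma-\rho}$. Proposition 2.1 then gives $K_{\nu,\rho-\gamma}(t)=\langle A_\nu,\mathbf z^\gamma\rangle_t$. The atoms $A_\nu$ with $\nu\in W(-\lambda)$ sum to $\chi_{-w_0\lambda}$ by [BBBG1, Theorem 2.1]. Now use (5.2). ∎

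**Remark 5.3.** Corollary 5.2 shows that each crystal Demazure atom carries a statistic whose generating functions, weight by weight, are the $K_{\nu\mu}(t)$. Our proof does not give a combinatorial description of such a statistic, even in type A. By [Al] the factor $\mathbf z^\rho$ cannot be dropped in general, but we do not claim that it is the smallest shift that works.

## 6. Whittaker functions and Demazure flags

We first record the dual form of the positivity.

**Theorem 6.1.** *Let $\lambda$ be dominant, and let $h$ be an $\mathbb N[t,t^{-1}]$-linear combination of the elements $C_w$. Then $F(h,\lambda)$ is a sum of Demazure characters with coefficients in $\mathbb N[t,t^{-1}]$.*

*Proof.* We may assume that $h=C_w$. By Proposition 3.2, the coefficient of each power of $t$ in $F(C_w,\lambda)$ is the character of an admissible module. Expand this character in $t$-keys by Theorem 5.1 and set the parameter equal to zero. We find that it is a nonnegative integer combination of Demazure characters.

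By Proposition 2.1 at $t=0$, the total coefficient of $\kappa_\nu$ in $F(C_w,\lambda)$ is

$$
\langle\mathbf z^\rho C_w\mathbf z^\lambda,\ A_{-\nu}\rangle_t, \tag{6.1}
$$

which is a polynomial in $t$. ∎

Setting $t=1$ in (6.1) gives linear inequalities among the weight multiplicities of a Demazure atom $A$. If $[\mu]A$ denotes the coefficient of $\mathbf z^\mu$, then for all $w\in W$ and all dominant $\lambda$,

$$
\sum_{u\leqslant w}(-1)^{\ell(w)-\ell(u)}P_{u,w}(1)\;[-u\lambda-\rho]A\ \geqslant\ 0 .
$$

*Proof of Theorem 1.2.* We use the base case and the recursion of [BBBG2, §3]. The value $\phi_w(\varpi^{-\lambda}y)$ vanishes unless $\lambda+\rho$ is dominant. When it is nonzero, it equals a power of $v$ times

$$
\mathfrak T_w\mathfrak T_y^{-1}\mathbf z^\lambda,\qquad\text{where}\quad
\mathfrak T_i=(1-v\mathbf z^{-\alpha_i})\partial_i-1 .
$$

Put $t=v^{-1}$. From (2.1) we obtain $\mathbf z^\rho\,\mathfrak T_i\,\mathbf z^{-\rho}=-vT_i$. Also

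$$
\prod_{\alpha>0}(v\mathbf z^{-\alpha}-1)=v^N\mathbf z^{-2\rho}D .
$$

So the quotient in the theorem is a power of $t$ times $F(T_wT_y^{-1},\lambda+\rho)$.

Dyer and Lehrer [DL] proved that $T_wT_y^{-1}$ is an $\mathbb N[t,t^{-1}]$-linear combination of the elements $C_u$. Theorem 6.1 now applies. ∎

The spherical Whittaker function corresponds to $h=C_{w_0}$. Proposition 3.2 gives $F(C_{w_0},\lambda+\rho)=\chi_\lambda$, which is the Casselman–Shalika formula.

We turn to Theorem 1.3. For $\nu=w\lambda$, with $\lambda$ dominant and $w$ shortest, define

$$
P(\nu)=H^0(X_w,\mathcal L_\lambda),\qquad Q(\nu)=H^0\bigl(X_w,\mathcal L_\lambda(-\partial X_w)\bigr).
$$

The $P(\nu)$ are the dual Demazure modules, and $\operatorname{ch}P(\nu)=\kappa_\nu$. A *Demazure flag*, also called an excellent filtration, is a filtration with successive quotients of this form. By van der Kallen's criterion [vdK, §3.2], a finite-dimensional $B$-module $E$ has a Demazure flag if and only if $H^1(B,E\otimes Q(\nu))=0$ for all $\nu$.

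**Theorem 6.2.** *Every admissible $B$-module has a Demazure flag.*

*Proof.* The lowest degree of (3.2) gives

$$
\operatorname{gr}_{N-\ell(w)}\Delta_w=\omega_X^{-1}\otimes R\pi_*\omega_Z .
$$

Schubert varieties have rational singularities, and their canonical sheaves are known [BK, Chapter 3]:

$$
R\pi_*\omega_Z=\omega_{X_w}=\mathcal L_{-\rho}(-\partial X_w)\otimes\mathbb C_\rho .
$$

The character $\mathbb C_\rho$ is determined by the weight $\rho-w\rho$ of $\omega_{X_w}$ at the point $wB$. It follows that

$$
Q(\nu)=\Gamma_{N-\ell(w)}(\Delta_w,\lambda)\otimes\mathbb C_{-\rho}.
$$

If $E$ is admissible, then $E\otimes Q(\nu)$ is therefore one of the modules in Theorem 4.1. Its higher $B$-cohomology vanishes, and the criterion applies. ∎

*Proof of Theorem 1.3.* By Beilinson–Bernstein localization [BB], we have

$$
L=H^0(X,\mathrm{IC}_w\otimes\mathcal L_{\lambda-\rho})
$$

for some $w\in W$ and some dominant $\lambda$. The spaces $H^0(X,F_p\mathrm{IC}_w\otimes\mathcal L_{\lambda-\rho})$ are finite-dimensional $B$-submodules of $L$. They vanish for small $p$ and exhaust $L$. By Theorem 3.1 their successive quotients are the modules $\Gamma_p(\mathrm{IC}_w,\lambda)$. Each of these has a Demazure flag by Theorem 6.2, and refining the Hodge filtration by these flags proves the theorem. ∎
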